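\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\E{\mathbf{E}}
\def\var{\mathbf{var}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\sC{\mathsf{C}}
\def\fd{\mathfrak{d}}
\def\ba{{\bar a}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Estimation with Orthogonally Invariant Mixing: Low-Degree Polynomials Cannot Beat\\ Vector Approximate Message Passing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random vector with $n$ i.i.d.\ components is multiplied by a known matrix and observed through a componentwise channel. When the state evolution equations have several fixed points, message passing stops at the worst one, and it is conjectured that no efficient algorithm does better. We prove the low-degree form of this conjecture for orthogonally invariant matrices with an arbitrary bounded spectrum and general priors and channels. If the fixed point reached by vector approximate message passing (VAMP) is stable, no polynomial of degree $o(\sqrt n)$ has a smaller asymptotic mean-squared error. The polynomial may use the singular vectors of the matrix as its variables, and its coefficients may depend arbitrarily on the singular values and the measurements. We also prove low-degree hardness up to the conjectured threshold for weak recovery in phase retrieval with any bounded spectrum. The proof is an induction on the degree, in which each step is one step of state evolution.
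\end{abstract}

\section{Introduction}
Let $x\in\R^n$ have independent components with law $p_X$. The vector is mixed by a known matrix $\Phi\in\R^{m\times n}$, and the components of the result are observed through independent uses of a channel:
\begin{equation}\label{eq:model}
z=\Phi x,\qquad y_i\sim p_{Y|Z}(\,\cdot\mid z_i),\quad i=1,\ldots,m.
\end{equation}
The task is to estimate $x$ from $y$ and $\Phi$.

Building on Guo and Wang \cite{GuoW}, Rangan \cite{Rangan10} analyzed this problem for large sparse matrices through a recursion called \emph{state evolution} (SE). The error of relaxed belief propagation converges to the worst fixed point of SE, and the best fixed point bounds the error of every estimator from below. When the two differ, two questions remain. What error is possible at all, and what error is possible with a reasonable amount of computation?

For dense i.i.d.\ Gaussian matrices, SE holds for approximate message passing (AMP) \cite{BayatiM,Rangan11,JavanmardM}, and the first question was answered in \cite{Barbier}. The standard model for matrices that are ill-conditioned, or that have orthogonal rows, is the larger class of \emph{orthogonally invariant} matrices. There the role of AMP is taken by orthogonal AMP \cite{MaP} and vector AMP (VAMP) \cite{VAMP,GVAMP,Pandit}. The optimal error has a replica prediction \cite{Kabashima,Maillard}, proved for linear models at high noise in \cite{LiFSW}.

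The conjectured answer to the second question is that message passing is optimal among efficient algorithms \cite{Barbier,Maillard}. Lower bounds of this kind can at present be proved only for restricted classes. One such class is first-order methods. AMP is optimal among them for Gaussian matrices \cite{CMW}, and there is a related result for spiked matrices with invariant noise \cite{DudejaLM}. A class that imposes no iterative structure is that of \emph{low-degree polynomials} \cite{SchrammW}.

This paper proves the conjectured lower bound for low-degree polynomials.
\begin{itemize}
\item \emph{The error of VAMP is a lower bound.} For every bounded spectrum, every prior with a finite fourth moment and a wide class of channels, each stable fixed point of SE bounds the error of all estimators of degree $o(\sqrt n)$.
\item \emph{The singular value decomposition is free.} Degree is measured in the entries of the singular vectors. Thus the pseudoinverse and all spectral projections of $\Phi$ have degree two. The dependence on $y$ is unrestricted.
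\item \emph{The threshold for weak recovery.} In problems such as phase retrieval, these estimators have vanishing correlation with $x$ below the threshold predicted in \cite{Maillard}.
\end{itemize}

The closest earlier results concern rank-one matrices in i.i.d.\ Gaussian noise. Montanari and Wein \cite{MontanariW} proved that AMP is optimal there at constant degree, and Sohn and Wein \cite{SohnW} found the sharp threshold for weak recovery. Li \cite{Li} reached degree $o(n^{1/60})$. Fu, Jones, Sohn and Wein \cite{FJSW} reached degree $o(n)$ under a stability condition like ours. Those proofs use graph expansions that rest on the independence of the noise entries. To our knowledge, no low-degree bound matching SE was known for general orthogonally invariant matrices, even at constant degree.

\subsection{Organization}
Section~\ref{sec:ex} lists examples, and Section~\ref{sec:se} reviews SE. Section~\ref{sec:ld} defines the estimators and explains the idea of the proof. The results are stated in Section~\ref{sec:main} and proved in the appendices.

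\section{Examples and Applications}\label{sec:ex}
Throughout, $\Phi=USV^T$, where $S$ is an $m\times n$ diagonal matrix and $U,V$ are independent Haar orthogonal matrices.

\paragraph{Matrices}
The model includes random matrices with orthogonal rows or columns, matrices with a prescribed condition number, i.i.d.\ Gaussian matrices, and products of such matrices. When $S$ is random, we condition on it.

\paragraph{Channels}
Every channel with a transition density or a countable output alphabet is allowed. This includes Gaussian noise, bounded noise, logistic outputs, quantizers and $y_i=\mathrm{sign}(z_i)$. Noiseless phase retrieval, $y_i=|z_i|$, is also allowed.

\paragraph{Priors and compressed sensing}
The prior may be discrete, continuous or mixed. Noiseless compressed sensing is represented by $m=n$, $S=I$ and a channel that reveals $z_i$ with probability $\alpha$ and erases it otherwise. The number of measurements is then about $\alpha n$.

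\section{Review of State Evolution}\label{sec:se}
Let $n/m\to\beta$, and let $s^2$ have the limiting eigenvalue distribution of $\Phi^T\Phi$. Normalize so that $\E x_j^2=1$ and $\beta\E s^2=1$.

VAMP passes messages among the four vectors
\[
x,\qquad V^Tx,\qquad SV^Tx,\qquad z,
\]
which we number $a=1,2,3,4$. Vectors $1$ and $2$ differ by a rotation, as do vectors $3$ and $4$. We write $\ba$ for the partner of $a$ in these pairs. Vector $a$ receives from its partner a message that behaves like an observation in Gaussian noise of precision $\gamma_a$. For $\gamma\in[0,\infty)^4$, the resulting mean-squared errors (MSEs) per component are
\begin{equation}\label{eq:mse}
\begin{aligned}
\cE_1(\gamma)&=\E\,\var(x\mid\sqrt{\gamma_1}\,x+w),&
\cE_2(\gamma)&=\E\frac{1}{1+\gamma_2+\gamma_3s^2},\\
\cE_4(\gamma)&=\E\,\var(z\mid y,\sqrt{\gamma_4}\,z+w),\qquad&
\cE_3(\gamma)&=\E\frac{\beta s^2}{1+\gamma_2+\gamma_3s^2}.
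\end{aligned}
\end{equation}
In these formulas $x\sim p_X$, $z\sim\cN(0,1)$ and $y\sim p_{Y|Z}(\cdot\mid z)$ denote single components, and $w\sim\cN(0,1)$ is independent of them. The SE map $\Psi$ is
\begin{equation}\label{eq:se}
\Psi_\ba(\gamma)=\frac1{\cE_a(\gamma)}-1-\gamma_a,\qquad a=1,\ldots,4.
\end{equation}

Comparison with linear estimation gives $\Psi\ge0$. The derivative of a scalar MSE with respect to the precision is minus the mean square of the conditional variance \cite{GWSV}. Hence $-\partial\cE_a/\partial\gamma_a\ge\cE_a^2$, and $\Psi$ is nondecreasing in every coordinate. Its iterates from $0$ therefore increase to a limit $\gamma^*$. If finite, this limit is the least fixed point.

Under Lipschitz conditions on its estimation functions, VAMP with posterior-mean estimators follows this recursion \cite{VAMP,Pandit}. Its MSE tends to $\cE_1(\gamma^*)$ when first $n$ and then the number of iterations grows. We use this fact only to interpret our results.

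For i.i.d.\ Gaussian matrices, the Marchenko--Pastur law reduces the fixed-point equations to
\[
\mu=\cE_1(\gamma),\qquad 1+\gamma_4=1/\mu,\qquad \gamma_1=\frac{\mu-\cE_4(\gamma)}{\beta\mu^2}.
\]
Up to normalization, these are the fixed-point equations of \cite{Rangan10}.

\section{Low-Degree Estimators}\label{sec:ld}
\subsection{Definition}
\begin{definition}
An \emph{estimator of degree $D$} is a map $F(U,V,y)\in\R^n$ whose components are polynomials of total degree at most $D$ in the entries of $U$ and $V$. The coefficients are arbitrary measurable functions of $y$ and $S$.
\end{definition}

Every polynomial of degree $D/2$ in the entries of $\Phi$ is such an estimator. A fixed number of VAMP iterations with polynomial estimation functions has bounded degree, since the matrix inversions in VAMP act only on $S$.

\subsection{Idea of the Proof}
The following outline is informal and is not used later. Take a single orthogonal matrix $O$ with $Ov=u$, where $u$ and $v$ are unit vectors. Column $j$ of $O$ is $v_ju$ plus noise orthogonal to $u$. A polynomial responds to $v_j$ through its gradient $H$ along that column, with signal-to-noise ratio
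\[
\frac{\ip uH^2}{|H|^2-\ip uH^2}.
\]
Now $H$ is an estimator of $u$ of lower degree, so this ratio can be bounded by induction. The same applies to higher derivatives. The polynomial then does no better than an estimator that sees $v_j$ in scalar Gaussian noise.

The relations $O^TO=OO^T=I$ allow us to write the polynomial so that $H$ is divergence-free. This is the condition that orthogonal AMP imposes by design \cite{MaP}, and it produces the subtraction of $\gamma_a$ in \eqref{eq:se}.

The induction controls the ratio $\E\ip vF^2/\E|F|^2$. Each step makes an error $o(1)$ in this ratio. The errors do not accumulate, because SE contracts near a stable fixed point.

\section{Large System Analysis}\label{sec:main}
\subsection{Modeling Assumptions}
\begin{assumption}\label{as}
The prior and the channel do not depend on $n$, and $n/m\to\beta\in(0,\infty)$.
\begin{itemize}
\item[(a)] The $x_j$ are i.i.d., with $\E x_j^2=1$ and $\E x_j^4<\infty$.
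\item[(b)] $U$, $V$ and $x$ are independent. The diagonal entries $s_j$ of $S$ are deterministic and uniformly bounded. With $s_j=0$ for $j>m$, the empirical law of $s_1,\ldots,s_n$ converges to the law of $s$, and $\beta\E s^2=1$.
\item[(c)] For a scalar input $z\sim\cN(0,1)$, one of the following holds: $|z|$ is a function of $y$; or, with positive probability, the law of $z$ given $y$ has a nonzero absolutely continuous part.
\end{itemize}
\end{assumption}

\subsection{Lower Bound}
Call $\gamma\in(0,\infty)^4$ a \emph{barrier} if $\Psi_a(\gamma)<\gamma_a$ for all $a$. Equivalently,
\begin{equation}\label{eq:barrier}
\cE_a(\gamma)>\frac1{1+\gamma_a+\gamma_\ba},\qquad a=1,\ldots,4.
\end{equation}
By monotonicity, SE started from zero never passes a barrier. The main result says that low-degree estimators do not pass it either.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as}, let $\gamma$ be a barrier and let $D=o(\sqrt n)$.
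\begin{itemize}
\item[(a)] For every $\epsilon>0$ there are events $G_n$ with $\Pr(G_n)\to1$ such that every estimator $F$ of degree $D$ satisfies
\[
\E\Big[1_{G_n}\frac{\ip xF^2}{|x|^2}\Big]\le\big(1-\cE_1(\gamma)+\epsilon\big)\,\E\big[1_{G_n}|F|^2\big].
\]
\item[(b)] With the infimum taken over estimators of degree $D$,
\[
\liminf_{n\to\infty}\ \inf_F\ \frac1n\E|x-F|^2\ \ge\ \cE_1(\gamma).
\]
\end{itemize}
\end{theorem}
\begin{IEEEproof}
See Appendices~\ref{app:pre}--\ref{app:main}.
\end{IEEEproof}

Part (a) bounds a squared correlation. It therefore remains informative when $x$ and $-x$ cannot be distinguished.

\subsection{Optimality of VAMP and Weak Recovery}
A fixed point $\gamma\in[0,\infty)^4$ is \emph{stable} if the Jacobian of $\Psi$ at $\gamma$ has spectral radius less than one. Derivatives on the boundary are one-sided.

\begin{theorem}\label{thm:opt}
Under Assumption~\ref{as}, let $D=o(\sqrt n)$.
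\begin{itemize}
\item[(a)] Both conclusions of Theorem~\ref{thm:main} hold for every stable fixed point $\gamma$. In particular, if $\gamma^*$ is finite and stable, no estimator of degree $D$ has asymptotic MSE below the VAMP value $\cE_1(\gamma^*)$.
\item[(b)] In the scalar model \eqref{eq:mse}, suppose that $\E x=0$ and $\E(z\mid y)=0$, and put $\kappa=\var(\E(z^2\mid y))$. If
\begin{equation}\label{eq:wr}
\kappa\,(\beta\E s^4-1)<1,
\end{equation}
then $\ip xF/|x|\to0$ in probability for every sequence of estimators of degree $D$ with $\E|F|^2\le1$.
\end{itemize}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:opt}.
\end{IEEEproof}

Part (a) does not require the fixed point to be unique. It gives a gap between low-degree and optimal estimation whenever $\gamma^*$ is stable and the minimum MSE is below $\cE_1(\gamma^*)$.

The boundary of \eqref{eq:wr} is the algorithmic threshold predicted in \cite{Maillard}. For Gaussian matrices it is the spectral threshold $m/n=1/\kappa$ of \cite{MondelliM}. Beyond it the fixed point $0$ is unstable, and VAMP needs an informative start such as the spectral initialization studied in \cite{Zhang}. Part (a) then applies to any stable nonzero fixed point.

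\section{Conclusions}
The fixed point at which message passing stops is also a limit for all estimators of degree $o(\sqrt n)$, whatever the bounded spectrum of the matrix.

We expect the bound to persist up to degree $o(n)$, but our comparison of Haar and Gaussian integrals needs $D^2=o(n)$. We have not treated marginally stable fixed points. Finally, these are second-moment bounds for polynomials, and they are evidence rather than proof of hardness for all efficient algorithms. Lattice reduction can outperform message passing in noiseless problems \cite{GamarnikZ}, and the general low-degree conjecture has counterexamples \cite{Mao}.

\appendices

\section{Preliminary Definitions}\label{app:pre}
\subsection{The Block Model}
Appendix~\ref{app:main} reduces the problem, by revealing side information, to the following model.

Put $n_1=n_2=n$, $n_3=n_4=m$ and $\nu_a=n_a-2$. The row and column indices of $V$ have \emph{types} $1$ and $2$. Those of $U$ have types $4$ and $3$. We group the types into three \emph{nodes}, $\{1\}$, $\{2,3\}$ and $\{4\}$. Note that $a$ and $\ba$ always lie in different nodes.

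There are four random unit vectors $v^a\in\R^{n_a}$. The indices at each node are partitioned into \emph{blocks} of size at most $b$. At the middle node we partition $\{1,\ldots,\max(m,n)\}$. For a block $J$, let $v^a_J$ consist of the coordinates of $v^a$ that lie in $J$, and let $v_J$ collect the $v_J^a$ over the types $a$ of its node. Blocks of different nodes are regarded as distinct.

Fix $\gamma\in(0,\infty)^4$, and let $\omega^a=v^a+\cN(0,I/(\gamma_an_a))$ with independent noises. We assume:
\begin{itemize}
\item[(B1)] The $v_J$ are independent. Every $|v^a_J|^2$ is deterministic and at most $n^{-1/2}$.
\item[(B2)] There are constants $e_a$ such that
\[
\E|v^a-\E(v^a\mid\omega)|^2\ \ge\ e_a\ >\ (1+\gamma_a+\gamma_\ba)^{-1}.
\]
\item[(B3)] Given $v$, the matrices $V$ and $U$ are independent and uniform on the sets of orthogonal matrices with $Vv^2=v^1$ and $Uv^3=v^4$.
\end{itemize}
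Let $1\le D=o(\sqrt n)$. Through Appendix~\ref{app:haar}, all constants $C$ and all terms $o(1)$ depend only on $\gamma$, $(e_a)$, $b$ and the sequences $m$ and $D$.

\subsection{Harmonic Polynomials}
Let $W$ be an array of independent standard complex Gaussians, and give polynomials the norm $\|h\|^2=\E|h(W)|^2$. This is the Bargmann--Fock norm. Monomials are orthogonal, and multiplication by $W_\alpha$ is adjoint to $\partial/\partial W_\alpha$. If $\Theta$ is a real orthogonal projection, then $h(\Theta W)=\E(h(W)\mid\Theta W)$. For $\deg h\le D$ and $\deg h_\alpha<D$, expansion in monomials and duality give
\begin{equation}\label{eq:fock}
\|\nabla h\|^2\le D\|h\|^2,\qquad
\Big\|\sum_\alpha W_\alpha h_\alpha\Big\|^2\le D\sum_\alpha\|h_\alpha\|^2,\qquad
\|h-h\circ\Theta\|\le\|(I-\Theta)\nabla h\|.
\end{equation}
When the coefficients depend on $v$, the norm $\|\cdot\|$ includes the expectation over $v$.

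Consider polynomials in a pair of square matrices $(V,U)$. For an index $j$ of type $a$, let $\nabla^a_j$ be the gradient along the corresponding row or column. Its components have type $\ba$. A polynomial $f$ is \emph{harmonic} if
\[
\nabla_j^a\cdot\nabla_{j'}^af=0\quad\text{for all }a,j,j'.
\]
A vector $F=(F_j)$ of type $a$ is \emph{divergence-free} if $\sum_j\nabla^a_jF_j=0$. If $f$ is harmonic, then so are its derivatives, and $\nabla^a_jf$ is a divergence-free vector of type $\ba$.

Let $p^\circ$ denote the orthogonal projection of $p$ onto the harmonic polynomials. By adjointness, if $p$ is homogeneous of degree $k$, then $p-p^\circ$ is a sum of entries of $V^TV$, $VV^T$, $U^TU$ and $UU^T$, each multiplied by a polynomial of degree $k-2$. These entries are constant on the orthogonal groups. By induction, \emph{every polynomial agrees on the orthogonal groups with a harmonic polynomial of no larger degree.}

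\subsection{A Gaussian Surrogate}
Let $t_V\sim\cN(1,1/\nu_1)$ and $t_U\sim\cN(1,1/\nu_4)$ be independent, and put
\[
M(t)=\big(t_V\,v^1(v^2)^T,\ t_U\,v^4(v^3)^T\big).
\]
Let $\sC=\sC(v)$ be a positive semidefinite operator on pairs of matrices, and let $W$ be independent of $v$. Define
\[
\iota_\sC f=\E_t\,f\big(M(t)+\sC^{1/2}W\big).
\]
Taylor expansion in a second, independent complex Gaussian gives
\begin{equation}\label{eq:add}
\|\iota_{\sC+\sC'}f\|^2=\sum_{r\ge0}\frac1{r!}\,\E\ip{\iota_\sC\nabla^rf}{\sC'^{\otimes r}\iota_\sC\nabla^rf}.
\end{equation}
In particular, $\|\iota_\sC f\|$ is nondecreasing in $\sC$.

We need covariances in which the noise is reduced on a small set $T$ of blocks. Fix a small constant $\sigma>0$, chosen below. For each type $a$, let $I_T$ be the projection onto the coordinates in $T$, and let $w_T$ be the unit vector along $(I-I_T)v^a$. Set
\[
\Pi^a_T=I-I_T-w_Tw_T^T,\qquad \Sigma^a_T=\Pi^a_T+\sigma I_T,\qquad \Lambda^a_T=I-(1-\sigma)I_T.
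\]
The normalizing constant in $w_T$ is deterministic by (B1). We write $\iota_T$ for the map associated with
\[
\sC_T=\nu_1^{-1}\,\Sigma^1_T\otimes\Sigma^2_T\ \oplus\ \nu_4^{-1}\,\Sigma^4_T\otimes\Sigma^3_T,
\]
and we write $\iota=\iota_\emptyset$.

\begin{proposition}\label{prop:gauss}
For large $n$, all real harmonic polynomials $f,F_1,\ldots,F_n$ of degree at most $D$ satisfy
\begin{align}
\|\ip{v^1}{\iota F}\|^2&\le(1-e_1+o(1))\|\iota F\|^2,\label{eq:g1}\\
\|\iota\nabla^rf\|^2&\le(CnD)^r\|\iota f\|^2,\qquad r\ge0.\label{eq:g2}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:haar}
In the block model, every vector $F(V,U)$ of real polynomials of degree at most $D$ satisfies
\[
\E\ip{v^1}F^2\le(1-e_1+o(1))\,\E|F|^2.
\]
\end{proposition}

\section{Proof of Proposition~\ref{prop:gauss}}\label{app:gauss}
The argument is a cavity computation on one block at a time. It lets the estimator see a few blocks, in the spirit of the pinning method \cite{Montanari08}. It uses those blocks to approximate $v^a$ by Maurey's sampling argument.

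\subsection{The Induction Hypothesis}
For $c\in\R$, define
\[
\Gamma_a(c)=\E\big|\E[v^a-c(\omega^a-v^a)\mid\omega]\big|^2 .
\]
The vector $v^a-c(\omega^a-v^a)$ has second moment $1+c^2/\gamma_a$. Its conditional variance is $(1+c)^2$ times that of $v^a$. Hence
\begin{equation}\label{eq:Gamma}
\Gamma_a(c)\le1+c^2/\gamma_a-(1+c)^2e_a.
\end{equation}
Take $c_a=\gamma_a/(1+\gamma_\ba)$. By (B2), the right side at $c=c_a$ is strictly below $\gamma_\ba/(1+\gamma_\ba)$. We may therefore choose $\sigma\in(0,1/4)$ so that, for all $a$, it is strictly below the number $q_a$ defined by
\[
q_a/(1-q_a)=(1-4\sigma)\gamma_\ba .
\]

Choose integers $K\to\infty$ with $KD=o(\sqrt n)$. A triple $(T,P,f)$ has \emph{level $d$}, where $0\le d\le D$, if:
\begin{itemize}
\item $T\subset P$ are sets of blocks with $|P|\le2K(D-d)$; and
\item $f$ is harmonic of degree at most $d$, with coefficients that are bounded real functions of $(v_J)_{J\in P}$.
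\end{itemize}
The same definition applies to vectors $F$. By (B1), $|I_Pv^a|^2\le2KD/\sqrt n=o(1)$.

For large $n$, we prove the following for $d=0,\ldots,D$ in turn.

\smallskip\noindent
$(\mathrm H_d)$: \emph{If $(T,P,F)$ has level $d$ and $F$ is divergence-free of type $a$, then}
\[
\|\ip{v^a}{\iota_TF}\|^2\le q_a\,\E\ip{\iota_TF}{\Lambda^a_T\,\iota_TF}.
\]

For the rest of this appendix, fix $d$ and assume $(\mathrm H_{d'})$ for all $d'<d$. This assumption is empty when $d=0$. No constant below depends on $d$.

\subsection{Bounds on Derivative Tensors}
Call a matrix \emph{local} if it is a finite sum of terms $hh^T$, where each $h$ is a bounded real vector function of at most $K$ blocks. Coordinate projections are local. So is $\Sigma^a_T$, by Lagrange's identity
\[
\Pi_T^a=\sum_{j<k}(w_k\delta_j-w_j\delta_k)(w_k\delta_j-w_j\delta_k)^T .
\]
Here $w=w_T$, the $\delta_j$ are the coordinate vectors, and the sum is over coordinates outside $T$.

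Next, draw $K$ blocks $J_1,\ldots,J_K$ independently, choosing $J$ with the deterministic probability $|v^a_J|^2$. Put
\[
\tilde v=\frac1K\sum_{l=1}^K\frac{I_{J_l}v^a}{|v^a_{J_l}|^2},\qquad B^a=\E(\tilde v\tilde v^T\mid v).
\]
Given $v$, the vector $\tilde v$ has mean $v^a$ and covariance at most $I/K$. So $B^a$ is local, and
\begin{equation}\label{eq:B}
v^a(v^a)^T\preceq B^a\preceq v^a(v^a)^T+I/K.
\end{equation}

\begin{lemma}\label{lem:replace}
Let $(T,P,f)$ have level $d$, and let $T'$ be $T$ or $T\cup\{J\}$ for one block $J$. For $r\ge1$, let $H$ be the tensor of $r$th derivatives of $f$, with a fixed choice of matrix for each derivative. It has $2r$ indices. For local matrices $A_1,\ldots,A_{2r}$, the quantity
\[
\E\ip{\iota_{T'}H}{(A_1\otimes\cdots\otimes A_{2r})\,\iota_{T'}H}
\]
does not decrease under either of the following changes at an index of type $a$:
\[
B^a\ \longmapsto\ (1-3\sigma)\gamma_\ba\Sigma^a_{T'},\qquad\qquad I\ \longmapsto\ C\Sigma^a_{T'}.
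\]
\end{lemma}
\begin{IEEEproof}
Expand the other $2r-1$ factors into their terms $hh^T$, and contract $H$ with these vectors. Each resulting vector $F$ is harmonic and divergence-free, of degree at most $d-r$. We may assume $r\le d$. The blocks in $P\cup T'$ and those used by the vectors $h$ number at most
\[
|P|+1+(2r-1)K\le2K(D-d+r).
\]
Thus $(\mathrm H_{d-r})$ applies to $F$.

Write $Y=\iota_{T'}F$ and $\lambda=\E\ip Y{\Lambda^a_{T'}Y}$, so that $\lambda\ge\sigma\|Y\|^2$. We have $\Sigma^a_{T'}=\Lambda^a_{T'}-w_{T'}w_{T'}^T$ and $|w_{T'}-v^a|=o(1)$. With \eqref{eq:B}, this gives
\[
\E\ip Y{B^aY}\le(q_a+o(1))\lambda,\qquad
\E\ip Y{\Sigma^a_{T'}Y}\ge(1-q_a-o(1))\lambda .
\]
Both claims follow from the definition of $q_a$.
\end{IEEEproof}

Placing $\Sigma^a_{T'}\otimes\Sigma^\ba_{T'}/\nu_a$ on the two indices of a derivative turns it into a derivative with respect to $W$. Start with all factors equal to $I$, replace them one at a time, and apply \eqref{eq:fock}. This gives
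\begin{equation}\label{eq:markov}
\|\iota_{T'}\nabla^rf\|^2\le(CnD)^r\|\iota_{T'}f\|^2.
\end{equation}

\subsection{Analysis of One Block}
Let $(T,P,f)$ have level $d$, let $J\notin P$, and put $T'=T\cup\{J\}$. For each type $a$ in the node of $J$, apply the projection $\Theta^a=\Pi^a_{T'}+I_T$ to the index of $W$ of that type. Let $\E_J$ denote substitution of the projected $W$. This is a conditional expectation.

Let $\mathcal C_J$ be the sigma algebra generated by the projected $W$ and all blocks other than $J$. It is independent of $(v_J,\omega_J)$, because $\Theta^a$ does not involve $v_J$. Moreover,
\[
(\Sigma^a_T)^{1/2}\Theta^a=(\Sigma^a_{T'})^{1/2}\Theta^a=\Pi^a_{T'}+\sqrt\sigma I_T .
\]
Consequently
\[
\E_J\iota_Tf=\E_J\iota_{T'}f=\psi(v_J),\qquad \psi(\theta):=\E_tf(M_\theta(t)+Z).
\]
Here $Z$ is $\mathcal C_J$-measurable, and $M_\theta$ is $M$ with $v_J$ replaced by free variables $\theta=(\theta^a_j)$. At the middle node, $\theta^2$ and $\theta^3$ are separate variables. We abbreviate $\partial_j^a=v^\ba\cdot\nabla_j^a$.

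\begin{lemma}\label{lem:block}
There is a polynomial $\varphi$ with $\mathcal C_J$-measurable coefficients such that averaging $\varphi(\theta+\omega_J-v_J)$ over the noise $\omega_J-v_J$ gives $\psi(\theta)$ for all $\theta$, and
\begin{equation}\label{eq:phi}
\|\varphi(\omega_J)\|\le(1+o(1))\|\iota_Tf\|.
\end{equation}
Also,
\begin{equation}\label{eq:first}
\Big\|\frac{\partial\psi}{\partial\theta^a_j}(v_J)-\E_J\iota_T\partial^a_jf\Big\|\le CD\|\iota_Tf\|.
\end{equation}
\end{lemma}
\begin{IEEEproof}
Gaussian smoothing is invertible on polynomials, and this determines $\varphi$. Hermite expansion in the noise gives
\begin{equation}\label{eq:herm}
\|\varphi(\omega_J)\|^2=\sum_{r\ge0}\frac1{r!}\sum_{a_1,\ldots,a_r}
\frac{\|\nabla_{\theta^{a_1}}\cdots\nabla_{\theta^{a_r}}\psi(v_J)\|^2}{\prod_i\gamma_{a_i}n_{a_i}},
\end{equation}
where the $a_i$ range over the node of $J$.

A derivative in $\theta^a_j$ acts inside $\E_t$ as $t\,\partial_j^a$, where $t$ is the scalar for the matrix carrying type $a$. For $t\sim\cN(1,1/\nu)$ and a polynomial $h$, we have
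\[
\E[e^{ut}h(t)]=e^{u+u^2/(2\nu)}\,\E h(t+u/\nu).
\]
Inside $\E_t$, multiplication by $t^r$ is therefore the same as applying
\begin{equation}\label{eq:t}
\E_\zeta\big(1+\zeta/\sqrt\nu+\nu^{-1}\partial_t\big)^r,\qquad\zeta\sim\cN(0,1).
\end{equation}
The operator $\partial_t$ is a matrix derivative contracted with the unit vectors $v^a$ and $v^\ba$. The case $r=1$, with \eqref{eq:markov}, proves \eqref{eq:first}.

Fix $a_1,\ldots,a_r$ with $r\le D$. Let $H$ be the corresponding tensor of $r$th derivatives of $f$, and put
\[
Q=\E\Big\langle\iota_{T'}H,\ \bigotimes_{i=1}^r\big[(1-3\sigma)\gamma_{a_i}\,I_J\otimes\Sigma^{\ba_i}_{T'}\big]\,\iota_{T'}H\Big\rangle .
\]
Here $I_J$ acts on the index of type $a_i$. Consider the tensor $\partial^{a_1}_{j_1}\cdots\partial^{a_r}_{j_r}f$, with $j_i\in J$, followed by $k$ operators $\partial_t$. We claim that its image under $\iota_{T'}$ has squared norm at most $(CnD)^kQ$.

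To see this, bound each contraction with $v^{\ba_i}$ by the factor $B^{\ba_i}$, and bound the other $2k$ contractions by $I$. Apply Lemma~\ref{lem:replace} to all these factors. The last $k$ derivatives are then derivatives in $W$, and \eqref{eq:fock} removes them.

Now expand \eqref{eq:t}, use $(\E|\zeta|^r)^{1/r}\le\sqrt r$, and recall that $\E_J$ is a contraction. The numerator in \eqref{eq:herm} is then at most $(1+C\sqrt{D/n})^{2r}Q$. By \eqref{eq:add}, for large $n$,
\[
\|\varphi(\omega_J)\|\le\|\iota_{\sC_{T'}+\sC'}f\|,\qquad
\sC'=\bigoplus_a\frac{1-2\sigma}{\nu_a}\,I_J\otimes\Sigma^\ba_{T'},
\]
where $a$ ranges over the node of $J$.

It remains to compare covariances. For a vector $h$ of such a type $a$, put $h'=\Pi^a_Th$. Then $h_J=h'_J+\ip{w_T}h(w_T)_J$, so that
\[
|\Pi^a_{T'}h|^2\le|h'|^2-|h_J'|^2,\qquad
(1-\sigma)|h_J|^2\le|h_J'|^2+\sigma^{-1}|(w_T)_J|^2|h|^2 .
\]
Adding these and using (B1) gives
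\[
\Sigma^a_{T'}+(1-2\sigma)I_J\preceq\Sigma^a_T+Cn^{-1/2}I.
\]
Since $\Sigma^\ba_{T'}=\Sigma^\ba_T\preceq I$, we obtain $\sC_{T'}+\sC'\preceq\sC_T+Cn^{-3/2}I$. Equations \eqref{eq:add} and \eqref{eq:markov} now give
\[
\|\varphi(\omega_J)\|^2\le e^{CD/\sqrt n}\|\iota_Tf\|^2 ,
\]
which is \eqref{eq:phi}.
\end{IEEEproof}

\subsection{The Induction Step}
Let $(T,P,F)$ have level $d$, with $F$ of type $a$. We treat two cases together: either $c=0$, or $F$ is divergence-free and $c=c_a$. In the second case $\sum_j\partial^a_jF_j=0$. In both cases, therefore,
\[
g:=\ip{v^a}{\iota_TF}=\sum_JY_J,\qquad
Y_J=\sum_{j\in J}\Big(v^a_j\,\iota_TF_j-\frac c{\gamma_an_a}\,\iota_T\partial^a_jF_j\Big),
\]
where $J$ ranges over the blocks at the node of $a$. By (B1) and \eqref{eq:markov},
\begin{equation}\label{eq:Y}
\|Y_J\|\le\big(n^{-1/4}+C\sqrt{D/n}\big)\|\iota_TF_J\|\le Cn^{-1/4}\|\iota_TF_J\|.
\end{equation}

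For $J\notin P$, put $g_J=\E(g\mid\mathcal C_J)$. We claim that
\begin{equation}\label{eq:infl}
\sum_{J\notin P}\|g-g_J\|^2\le CD\|g\|^2.
\end{equation}
The variable $g_J$ is obtained by applying $\E_J$ and averaging over $v_J$. We bound the effects of these two operations separately.

As a function of the blocks outside $P$ at this node, $g$ is a polynomial of degree at most $2D+1$. Each term of its Hoeffding (Efron--Stein) decomposition thus involves at most $2D+1$ of them. The squared effects of averaging over $v_J$ sum to at most $(2D+1)\|g\|^2$.

For $\E_J$, let $h$ be a row or column of $\nabla_Wg$ indexed by a type $a'$ of this node. Then $h\perp w_T$, so $\ip h{(I-I_{T'})v^{a'}}=-\ip{h_J}{v^{a'}_J}$. It follows that
\[
|(I-\Theta^{a'})h|^2=|h_J|^2+|\ip h{w_{T'}}|^2\le2|h_J|^2 .
\]
By \eqref{eq:fock}, $\sum_J\|g-\E_Jg\|^2\le2\|\nabla_Wg\|^2\le2D\|g\|^2$. This proves \eqref{eq:infl}.

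Now write $\|g\|^2=\sum_J\E[\bar gY_J]$. For $j\in J\notin P$, let $\psi_j$ and $\varphi_j$ be given by Lemma~\ref{lem:block} with $f=F_j$. We make three changes in the sum. By Cauchy--Schwarz, their costs, divided by $\|g\|\|\iota_TF\|$, are as follows.
\begin{itemize}
\item Dropping the blocks in $P$ costs at most $C\sqrt{KD}\,n^{-1/4}$, by \eqref{eq:Y}.
\item Replacing $g$ by $g_J$ costs at most $C\sqrt D\,n^{-1/4}$, by \eqref{eq:Y} and \eqref{eq:infl}. After this, $Y_J$ may be replaced by $\E_JY_J$ at no cost.
\item Replacing $\E_J\iota_T\partial^a_jF_j$ by $(\partial\psi_j/\partial\theta^a_j)(v_J)$ costs at most $CD/\sqrt n$, by \eqref{eq:first}.
\end{itemize}
All three costs are $o(1)$. By Gaussian integration by parts in $\omega^a_j-v^a_j$, the term that remains for block $J$ is
\[
\E\Big[\bar g_J\sum_{j\in J}\big(v^a_j-c(\omega^a_j-v^a_j)\big)\varphi_j(\omega_J)\Big].
\]
Condition on $\mathcal C_J$ and $\omega_J$. Independence and Cauchy--Schwarz bound the modulus of this term by
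\[
\|g\|\ \big\|\E[v^a_J-c(\omega^a_J-v^a_J)\mid\omega_J]\big\|\ \big\|(\varphi_j(\omega_J))_{j\in J}\big\|.
\]
The squares of the middle factors sum to at most $\Gamma_a(c)$. We have $\Lambda^a_T=I$ outside $P$ and $\Lambda_T^a\succeq\sigma I$. Summing over $J$ and using \eqref{eq:phi} therefore gives
\begin{equation}\label{eq:step}
\|g\|^2\le(\Gamma_a(c)+o(1))\,\E\ip{\iota_TF}{\Lambda^a_T\iota_TF}.
\end{equation}
With $c=c_a$, the strict inequality defining $\sigma$ shows that \eqref{eq:step} implies $(\mathrm H_d)$. This holds for all $n$ beyond a threshold that does not depend on $d$, so the induction is complete.

Finally take $d=D$ and $T=P=\emptyset$. With $c=0$, \eqref{eq:step} and \eqref{eq:Gamma} give \eqref{eq:g1}. Equation \eqref{eq:markov} gives \eqref{eq:g2}. \hfill$\blacksquare$

\section{Proof of Proposition~\ref{prop:haar}}\label{app:haar}
We show that $\iota$ is nearly an isometry on harmonic polynomials. The method is a perturbative use of integration by parts on the group, in the spirit of the Schwinger--Dyson equations \cite{CGM}.

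Given $v$, choose orthonormal bases of the spaces $(v^a)^\perp$. By (B3), $(V,U)=M(1,1)+O$, where $O$ is Haar on $O(n-1)\times O(m-1)$. The polynomial $\iota f$ depends only on the corresponding parts of $W$. From now on $W$ denotes those parts. Each of its two matrices has size $N\times N$, with $N=n-1$ or $m-1$, and the associated $\nu$ is $N-1$.

Write $\|\cdot\|_H$ for the $L^2$ norm over $v$ and $O$. With $\Delta$ the Laplacian in $W$, associate to a polynomial $p(W)$ the function
\[
[p]=(e^{-\Delta/2}p)(\sqrt\nu\,O).
\]

If $f$ is harmonic, the trace of two of its derivative indices over $\R^{n_a}$ is zero. Hence
\begin{equation}\label{eq:trace}
\text{a trace over $(v^a)^\perp$ equals minus the contraction of both indices with $v^a$.}
\end{equation}
Applying this to rows and to columns shows that $\Delta$ acts on $f(M(t)+W/\sqrt\nu)$ as the sum of $\nu^{-1}\partial_t^2$ over the two matrices. Thus $e^{\Delta/2}$ is the average over $t$, and
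\begin{equation}\label{eq:ident}
[\iota f]=f(V,U).
\end{equation}

\subsection{Functions on the Orthogonal Group}
For one of the two matrices, put
\[
\mathcal P=\sum_{i,i',j,j'}(W_{ij}+\partial_{ij})(W_{i'j'}+\partial_{i'j'})\,\partial_{ij'}\partial_{i'j}.
\]
Let $\mathcal R$ be the sum of $\mathcal P/\nu$ over both matrices. Let $\mathcal H_k$ be the space of functions $[h]$ with $h$ harmonic and homogeneous of degree $k$.

\begin{lemma}\label{lem:group}
The following hold uniformly over degrees at most $D$.
\begin{itemize}
\item[(a)] The spaces $\mathcal H_k$ are orthogonal, and $\|[h]\|_H=(1+o(1))\|h\|$ for harmonic $h$.
\item[(b)] $\displaystyle\|p-p^\circ\|^2\le\frac Cn\sum_{a,j,j'}\|\nabla^a_j\cdot\nabla^a_{j'}p\|^2$.
\item[(c)] There is an operator $\mathcal L$ that preserves each $\mathcal H_k$, has $\|\mathcal L-k\|\le1/2$ on $\mathcal H_k$, and satisfies $\mathcal L[p]=l[p]+[\mathcal Rp]$ for every $p$ homogeneous of degree $l$.
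\end{itemize}
\end{lemma}
\begin{IEEEproof}
We give the computations for one matrix. For two, take tensor products in (a), use the commuting projections for the four types in (b), and add the two operators in (c).

A homogeneous polynomial is $\ip A{W^{\otimes k}}/\sqrt{k!}$ for a symmetric tensor $A$, and its norm is $|A|$. It is harmonic exactly when $A$ is traceless in its row indices and in its column indices.

(a) We use two classical facts, valid for $k\le N/2$. First, the traceless tensors of order $k$ decompose as $\bigoplus_{\lambda\vdash k}V_\lambda\otimes S_\lambda$. Here the $S_\lambda$ are the irreducible representations of the symmetric group, and the $V_\lambda$ are absolutely irreducible real representations of $O(N)$, inequivalent for distinct partitions \cite{Weyl}. Second,
\[
\dim V_\lambda=\frac{\dim S_\lambda}{k!}\prod_{i=1}^k(N+r_i)
\]
for integers $r_i$ with $|r_i|\le2k$ \cite{ElSamraK}.

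For harmonic $h$, the tensor $A$ has the form $\bigoplus_\lambda A_\lambda\otimes I_{S_\lambda}$. By Schur orthogonality, its components are orthogonal in both norms. On the component $\lambda$,
\[
\frac{\|[h]\|_H^2}{\|h\|^2}=\frac{\nu^k\dim S_\lambda}{k!\dim V_\lambda}=1+O(D^2/N).
\]

(b) On $(\R^N)^{\otimes k}$, let $\tau_{\alpha\beta}$ be the trace over positions $\alpha,\beta$, and let $P_{\alpha\beta}$ exchange them. The Casimir operator of $O(N)$ is
\[
k(N-1)+2\sum_{\alpha<\beta}(P_{\alpha\beta}-\tau_{\alpha\beta}^*\tau_{\alpha\beta}).
\]
The orthogonal complement of the traceless tensors is spanned by equivariant images of tensors of order $k-2$. On that complement the Casimir operator is thus at most $(k-2)(N-1)+k^2$. It follows that $\sum_{\alpha<\beta}\tau_{\alpha\beta}^*\tau_{\alpha\beta}\succeq N-1-k^2$ there.

Apply this to the row indices and to the column indices of $A$. The two projections onto traceless tensors commute. For traces of type $\ba$, we have $2\sum_{\alpha<\beta}|\tau_{\alpha\beta}A|^2=\sum_{j,j'}\|\nabla^a_j\cdot\nabla^a_{j'}p\|^2$. This proves (b).

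(c) Take
\[
\mathcal L=-\frac1\nu\sum_{j<j'}\Big(\sum_i\big(W_{ij}\partial_{ij'}-W_{ij'}\partial_{ij}\big)\Big)^2 ,
\]
which is built from vector fields tangent to the group. On the set $WW^T=\nu I$, expanding the square gives
\[
\mathcal L=\sum_{i,j}W_{ij}\partial_{ij}-\Delta+\frac1\nu\sum_{i,i',j,j'}W_{ij}W_{i'j'}\partial_{ij'}\partial_{i'j}.
\]
Conjugation by $e^{\Delta/2}$ replaces $W$ by $W+\partial$, which gives the formula for $\mathcal L[p]$.

On a harmonic $h$ of degree $k$, every term of $\mathcal P$ containing a trace vanishes. The remaining term acts on $A$ as a sum of $k(k-1)$ transpositions of row indices. Hence $\mathcal Ph$ is harmonic and $\|\mathcal Ph\|\le k^2\|h\|$. Part (a) and $D^2=o(n)$ complete the proof.
\end{IEEEproof}

\subsection{Comparison of the Norms}
Write $p_l$ for the homogeneous parts of $p$, and define the seminorms
\[
\chi(p)^2=\sum_l\|[p_l]\|_H^2,\qquad \rho(p)^2=\sum_l\|[\mathcal Rp_l]\|_H^2 .
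\]
Let $\pi_k$ be the projection onto $\mathcal H_k$. By Appendix~\ref{app:pre}, $[p_l]-[p_l^\circ]$ lies in $\bigoplus_{k<l}\mathcal H_k$. For $k<l$, Lemma~\ref{lem:group}(c) gives
\[
\|\pi_k[p_l]\|_H\le\frac2{l-k}\|\pi_k[\mathcal Rp_l]\|_H .
\]
Orthogonality, Cauchy--Schwarz in $l$ and $\sum_{r\ge1}r^{-2}<2$ now yield
\begin{equation}\label{eq:rec}
\chi(p)\le2\|p\|+2\rho(p),\qquad \|[p]-[p^\circ]\|_H\le3\rho(p).
\end{equation}

Fix a harmonic $f$ of degree at most $D$, and put $p=\iota f$. We will show that $\rho(p)=o(1)\|p\|$.

A \emph{diagram} $\fd$ is a product of letters $W_{ij}$ followed by letters $\partial_{ij}$, summed over its indices. Each index occurs in exactly two letters, in positions of the same type. No index occurs in two letters $W$. Write $|\fd|$ for the number of letters. The empty diagram is the identity. A diagram has no more letters $W$ than letters $\partial$, so it does not raise the degree. The operator $\mathcal P$ is a sum of five diagrams with at most four letters each. We need two properties.

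First, for $L=C\sqrt D$ with a suitable $C\ge2$,
\begin{equation}\label{eq:diag}
\|\fd p\|\le L^{|\fd|}\|p\|.
\end{equation}
Indeed, suppose $\fd$ has $r$ letters $\partial$. Indices shared by two of them are traces, and \eqref{eq:trace} turns these into contractions with unit vectors. By \eqref{eq:g2}, the tensor produced by the letters $\partial$ has norm at most
\[
(C/n)^{r/2}\|\iota\nabla^rf\|\le L^r\|p\|.
\]
By \eqref{eq:fock}, each letter $W$ then costs a factor of at most $\sqrt D$.

Second, suppose $|\fd'|\le4$ and $\fd$ has at most $D$ letters $W$. Move the derivatives of $\fd'$ to the right in $\fd'\fd$. For each $k\le4$, there are at most $(4D)^k$ terms in which $k$ derivatives cancel $k$ letters $W$ of $\fd$. Each index of a cancelled $W$ has its other occurrence on a letter $\partial$ of $\fd$, and that letter survives. So no free summation over an index arises, and no index comes to be shared by two letters $W$. Each term is therefore a diagram with at most $|\fd|+4-2k$ letters.

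Let $X=\max_\fd\chi(\fd p)/L^{|\fd|}$. This is finite, because diagrams with more than $D$ derivatives annihilate $p$. Every diagram shifts the degree by a fixed amount. The second property and $L^2\ge4D$ therefore give
\[
\rho(\fd p)\le\frac Cn\sum_{\fd'}\chi(\fd'\fd p)\le\frac{CL^4}n\,XL^{|\fd|}=o(1)\,XL^{|\fd|},
\]
where $\fd'$ ranges over the ten diagrams in $\mathcal R$. Applying \eqref{eq:rec} and \eqref{eq:diag} to $\fd p$ gives $X\le2\|p\|+o(1)X$. Thus $X\le3\|p\|$ for large $n$. Taking $\fd$ empty gives $\rho(p)=o(1)\|p\|$, as claimed.

Next, \eqref{eq:trace}, \eqref{eq:g2} and Lemma~\ref{lem:group}(b) give $\|p-p^\circ\|^2\le C(D^2/n)\|p\|^2$. Combining this with \eqref{eq:ident}, \eqref{eq:rec} and Lemma~\ref{lem:group}(a), we obtain
\begin{equation}\label{eq:iso}
\|f-[(\iota f)^\circ]\|_H=o(1)\|\iota f\|,\qquad \|f\|_H=(1+o(1))\|\iota f\|.
\end{equation}

Finally, replace the components of $F$ by harmonic polynomials that agree with them on the groups. For fixed $v$, the map $p\mapsto[p^\circ]$ is linear and has norm at most $1+o(1)$. Since $|v^1|=1$, \eqref{eq:iso} and \eqref{eq:g1} give
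\[
\|\ip{v^1}F\|_H\le(1+o(1))\|\ip{v^1}{\iota F}\|+o(1)\|\iota F\|
\le\big(\sqrt{1-e_1}+o(1)\big)\|F\|_H .
\]
This proves the proposition. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
\subsection{Side Information}
We work on the event $x\ne0$, $z\ne0$, whose probability tends to one. On an enlarged probability space, write $V^Tx/|x|=\xi/|\xi|$, where $\xi\sim\cN(0,I_n)$ is independent of $x$. Let $v^1,\ldots,v^4$ be the unit vectors along $x$, $\xi$, $S\xi$ and $z$.

Partition the indices into consecutive blocks of length $b$, allowing a shorter last block. Let $\mathcal Y$ be the sigma algebra generated by $y$ and all the norms
\[
|x_J|,\qquad|\xi_J|,\qquad|(S\xi)_J|,\qquad|z_J| .
\]

Given $x$ and $\xi$, the vector $z$ is uniform on a sphere. Its radius $|x||S\xi|/|\xi|$ is determined by the first three families of norms. The channel acts componentwise. It follows that the blocks are independent given $\mathcal Y$. Property (B3) holds conditionally, by invariance of Haar measure.

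Each of $|x|^2/n$, $|\xi|^2/n$, $|S\xi|^2/m$ and $|z|^2/m$ tends to one in probability. The fourth moment assumption gives $\max_jx_j^2=o(\sqrt n)$ in probability, and Gaussian tail bounds give the same for the other three vectors. Hence (B1) holds conditionally, with probability tending to one.

For (B2), we need to know that revealing the norm of a long block changes its MSE very little. Related statements appear in compound decision theory \cite{GreenshteinR}.

\begin{lemma}\label{lem:side}
Fix Gaussian observation precisions. In each case below, revealing the stated norms lowers the total minimum MSE of the block by $o(b)$ as $b\to\infty$.
\begin{itemize}
\item[(a)] The $x_1,\ldots,x_b$ are i.i.d.\ with law $p_X$ and are observed in Gaussian noise. The norm $|x|$ is revealed.
\item[(b)] Both $\xi\sim\cN(0,I_b)$ and $S\xi$ are observed in Gaussian noise. The norms $|\xi|$ and $|S\xi|$ are revealed. The bound is uniform over diagonal $S$ with entries in a fixed bounded set.
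\item[(c)] The vector $z\sim\cN(0,I_b)$ is observed in Gaussian noise and through the channel. The norm $|z|$ is revealed.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Write $\omega$ for the Gaussian observations.

(a) We may reveal more, namely the multiset $\mathcal M$ of the entries. Let $Q$ be a finite quantizer, applied componentwise. The vector $Q(x)$ is independent of $\mathcal M$ given its own empirical distribution, and that distribution has entropy $O_Q(\log b)$. At precision $\gamma$, therefore,
\[
I(\mathcal M;\omega)\le I(\mathcal M;Q(x))+I(x;\omega\mid Q(x))
\le O_Q(\log b)+\frac{b\gamma}2\,\E(x_1-Q(x_1))^2 .
\]
Since $Q$ is arbitrary, $b^{-1}I(x;\omega\mid\mathcal M)\to I(x_1;\omega_1)$ for every $\gamma$. These functions of $\gamma$ are concave, and their derivatives are half the corresponding MSEs per component \cite{GSV}. The limit is differentiable, so the derivatives converge.

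For (b) and (c), we use the fact that the minimum MSE of a standard Gaussian variable is uniformly continuous in its joint law with the observations, in total variation. This follows by truncating the variable and the estimator.

(b) Order the indices by $s_i^2$, and let $k=\lfloor\sqrt b\rfloor$. Let $\xi^-$ and $\xi^+$ consist of the first and last $k$ coordinates. Fix an index $i$ between these groups.

The ratios $c^\pm=|S\xi^\pm|^2/|\xi^\pm|^2$ depend only on the directions of $\xi^\pm$, and $c^-\le s_i^2\le c^+$. Choose $\lambda^\pm\ge0$ with sum one and $\lambda^-c^-+\lambda^+c^+=s_i^2$. Form $\xi'$ from $\xi$ by rescaling $\xi^\pm$ so that its squared norm increases by $\lambda^\pm\xi_i^2$. Then
\[
|\xi|^2=\sum_{j\ne i}\xi_j'^2,\qquad|S\xi|^2=\sum_{j\ne i}s_j^2\xi_j'^2 .
\]

Given the directions and $\xi_i$, we have shifted two independent $\chi^2_k$ variables by at most $\xi_i^2$. The laws of $\xi'$ and $\xi$ thus differ by $O(k^{-1/2})$ in total variation. Also $\E|\xi-\xi'|=O(k^{-1/2})$, so the same bound holds for the laws of $(\xi',\omega)$ and $(\xi,\omega)$.

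Up to this error, revealing the two norms is the same as revealing them with coordinate $i$ omitted. The latter gives no further information about $\xi_i$. The $2k$ excluded indices contribute $o(b)$. The conclusion holds for the MSE of $S\xi$ as well, because $S$ is bounded.

(c) If $y_i$ determines $|z_i|$, nothing new is revealed. Otherwise, condition on $(y,\omega)$. The $z_i^2$ are then independent, and each has a nonzero absolutely continuous part with positive probability.

The convolution of two such parts dominates a nonzero continuous density. So there is a $\delta>0$ such that, with positive probability, the conditional law of $z_2^2+z_3^2$ dominates $\delta$ times the uniform law on an interval of length $\delta$. Group the indices $2,\ldots,b$ in pairs. The conditional law of $R=\sum_{i\ge2}z_i^2$ is then a mixture of translates of sums of $k$ independent uniform variables on $[0,\delta]$, where $k\to\infty$ in probability.

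Such a sum has a unimodal density whose maximum tends to zero. A bounded shift therefore changes its law by $o(1)$ in total variation. Hence the laws of $(z_1,y,\omega,z_1^2+R)$ and $(z_1,y,\omega,R)$ are $o(1)$ apart. Given $(y,\omega)$, the variable $R$ is independent of $z_1$. Symmetry of the indices completes the proof.
\end{IEEEproof}

\subsection{MSE Relationships}
Fix $\eta>0$ and put $\gamma'=(1+\eta)\gamma$. Let $\mu^a_J$ be the minimum MSE of block $J$ of the unnormalized vector of type $a$, from Gaussian observations with precisions $\gamma'$, in the model conditioned on $\mathcal Y$. The MSE decreases with the precisions, and the four normalized squared norms tend to one. So, with probability tending to one,
\[
\E\big[\,|v^a-\E(v^a\mid\omega,\mathcal Y)|^2\ \big|\ \mathcal Y\,\big]\ \ge\ \frac1{(1+\eta)n_a}\sum_J\mu^a_J .
\]
For large fixed $b$, Lemma~\ref{lem:side} and the law of large numbers show that $n_a^{-1}\sum_J\mu^a_J\ge\cE_a(\gamma')-\eta$ with probability tending to one. The law of large numbers applies for the following reasons.
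\begin{itemize}
\item For $a=1$, the terms for the full blocks are i.i.d.\ and integrable.
\item For $a=2,3$, the terms are independent with bounded variances.
\item For $a=4$, each term is a fixed function of $(|z_J|,y_J)$, the same function as for a standard Gaussian block. The law of any two blocks of $z$ converges in total variation to the standard Gaussian law, by the formula for spherical marginals and Scheff\'e's lemma. Truncating the terms and applying Chebyshev's inequality gives the lower bound.
\end{itemize}

The functions $\cE_a$ are continuous and \eqref{eq:barrier} is strict. Choose $\eta$ small and then $b$ large. With probability tending to one, (B2) then holds conditionally, with constants $e_a$ such that $e_1\ge\cE_1(\gamma)-\epsilon/2$.

Let $G_n\in\mathcal Y$ be the event that the conditional model satisfies (B1)--(B3). Given $\mathcal Y$, the coefficients of $F$ are constants. For large $n$, Proposition~\ref{prop:haar} gives, on $G_n$,
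\[
\E[\ip{v^1}F^2\mid\mathcal Y]\le q\,\E[|F|^2\mid\mathcal Y],\qquad q=1-\cE_1(\gamma)+\epsilon .
\]
Taking expectations proves (a), with $G_n$ empty for the finitely many remaining $n$.

For (b), we may assume $\epsilon<\cE_1(\gamma)$. Put $r^2=\E[|F|^2\mid\mathcal Y]$, and note that $|x|$ is $\mathcal Y$-measurable. On $G_n$,
\[
\E[|x-F|^2\mid\mathcal Y]\ge|x|^2-2\sqrt q\,|x|\,r+r^2\ge(1-q)|x|^2 .
\]
Since $\E[1_{G_n}|x|^2]/n\to1$ and $\epsilon$ is arbitrary, (b) follows. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:opt}}\label{app:opt}
The derivatives of $\cE_1$ and $\cE_4$ are minus the mean squares of the conditional variances. They are continuous up to precision zero, because the fourth moments are finite. So $\Psi$ is differentiable at each finite fixed point.

(a) The Jacobian $A$ at $\gamma$ has nonnegative entries and spectral radius less than one. The vector $u=\sum_{k\ge0}A^k\mathbf 1$ has positive entries and satisfies $Au=u-\mathbf 1$. As $\delta\downarrow0$,
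\[
\Psi(\gamma+\delta u)=\gamma+\delta u-\delta\mathbf 1+o(\delta).
\]
Thus $\gamma+\delta u$ is a barrier for small $\delta>0$. Apply Theorem~\ref{thm:main} and use the continuity of $\cE_1$.

(b) Here $\cE_a(0)=1$ for all $a$, so $\Psi(0)=0$. Up to terms $o(|\gamma|)$,
\[
\Psi_1=\gamma_3/\beta,\qquad\Psi_2=0,\qquad\Psi_3=\kappa\gamma_4,\qquad\Psi_4=\gamma_2+(\beta\E s^4-1)\gamma_3 .
\]
The Jacobian has spectral radius $\sqrt{\kappa(\beta\E s^4-1)}$, so $0$ is stable under \eqref{eq:wr}. By part (a) and Markov's inequality, for all $\delta,\epsilon>0$,
\[
\Pr\big(|\ip xF|>\delta|x|\big)\le\Pr(G_n^c)+\epsilon/\delta^2 .
\]
Let $n\to\infty$ and then $\epsilon\to0$. \hfill$\blacksquare$

\end{document}
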